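\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=1.0in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\ten}{\otimes}
\newcommand{\om}{\omega}
\newcommand{\vphi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\providecommand{\abs}[1]{\lvert#1\rvert}
\providecommand{\norm}[1]{\lVert#1\rVert}

\begin{document}

\title{Quantum Channels with Two Receivers: Cloning versus Measurement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a no-broadcasting theorem that is sharp and independent of the dimension. If two separated receivers can both predict the outcome of a randomly chosen measurement with probability $w$, then a classical table of answers predicts it with probability at least $w^2$. This holds for every family of measurements and for commuting-operator strategies. It gives exponential parallel repetition for all monogamy-of-entanglement games, and it shows that three players who agree up to an error $\eps$ are classical up to an error $O(\eps)$. We also show that the approximate fixed points of an antidegradable bistochastic channel are approximately fixed by a single entanglement breaking channel. Combined with Fourier analysis, the method proves that the entangled bias of three-player XOR games is NP-hard to approximate within any constant factor. Finally, the minimum output von Neumann entropy of the composed channels of Crann and Neufang over finite abelian groups is additive up to a factor of two.
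\end{abstract}

\maketitle

\section{Introduction}

Let\let\thefootnote\relax\footnotetext{2020 \emph{Mathematics Subject Classification} Primary: 81P47, 46L07; Secondary: 81P40, 43A35, 68Q17.\\[1ex] \emph{Keywords}: quantum channels, no-broadcasting, fixed points, monogamy of entanglement, XOR games, minimum output entropy.} $P_q=(P_q^a)_{a\in A}$, $q\in Q$, be measurements on a Hilbert space $H$, and let $q$ be drawn from a distribution $\pi$. Two receivers, who may be entangled with $H$ and with each other but cannot communicate, are told $q$ and asked to name the outcome of $P_q$. If they use commuting measurements $B_q$ and $C_q$, the probability that both succeed is the expectation of
\begin{equation}\label{Pi}
\Pi=\sum_{q\in Q}\sum_{a\in A}\pi(q)\,P_q^a\ten B_q^aC_q^a .
\end{equation}
This is a monogamy-of-entanglement game in the sense of \cite{TFKW}. Write $\om^*(P)$ for the supremum of $\norm{\Pi}$ over all strategies. Without entanglement, the receivers can only agree on a table of answers $f:Q\to A$, and their best success probability is
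\begin{equation}\label{om}
\om(P)=\max_{f}\norm{P_f},\qquad P_f=\sum_{q\in Q}\pi(q)P_q^{f(q)} .
\end{equation}
In terms of channels, $\om^*$ measures how well the information can be cloned, and $\om$ measures how well it survives an entanglement breaking channel.

Information that can be cloned perfectly is classical \cite{BCFJS,Li}. This principle accounts, for instance, for the result of Crann and Neufang that the channel $\Theta(\mu)$ attached to a measure on a finite group can be entanglement breaking only if the group is abelian \cite{CN}. Their paper closes with questions on degradability, additivity and cryptography. Such questions concern large tensor powers, so they call for approximate statements whose constants do not depend on the size of the system.

The general approximate statements known to us do depend on it. Those of \cite{BPH,QR} need the number of receivers to grow with the dimension, and the rounding procedure of \cite{KKMTV} loses a power of $\abs{Q}$. For the game \eqref{Pi}, there is a bound in terms of the overlaps of the measurements \cite{TFKW}, and it is known that $\om^*$ can exceed $\om$ \cite{JMRW}. Our main result is that, for every family of measurements,
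\begin{equation}\label{main}
\om(P)\leq\om^*(P)\leq\sqrt{\om(P)} ,
\end{equation}
and that neither the exponent nor the constant can be improved.

After fixing notation in section 2, we prove an operator form of \eqref{main} in section 3. We deduce a parallel repetition theorem with a universal exponent. We also show that adding a third player makes any two-player game sound against entanglement, at the cost of a constant factor in the gap. The general construction in \cite{KKMTV} loses a polynomial factor, and constant gaps were later obtained for specially designed algebraic tests \cite{IV}.

Section 4 treats fixed points. For any $k$ bistochastic channels $\Phi_l$ that are marginals of one channel, we find an entanglement breaking channel $\Psi$ with
\begin{equation*}
\Phi_1\Phi_1^*+\dots+\Phi_k\Phi_k^*\leq\mathrm{id}+(k-1)\Psi
\end{equation*}
as operators on Hilbert--Schmidt space. The proof tests an eigenvector against its closest product vector. This device is used for de Finetti theorems by Jeronimo, Wu and Xu \cite{JWX}, whose work is the closest to ours in method.

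In section 5 we show that H\aa stad's three-query test \cite{Ha} is sound against entangled players as it stands. It follows that the entangled bias of three-player XOR games is NP-hard to approximate within any constant factor. This statement is due to Vidick \cite{V}, but its proof rested on an analysis of a low-degree test in which an error was later found \cite{Ve}. The replacement for that analysis has weaker parameters \cite{JNVWY}, and we know of no later proof under polynomial-time reductions. The section ends with a separate and more elementary result on the minimum output entropy of the composed channels of \cite{CN}.

\section{Preliminaries}

Inner products are linear in the first variable, and $p_u$ denotes the projection onto a unit vector $u$. A \emph{measurement} is a finite family $(P^a)$ of positive operators with sum $1$. It satisfies $(P^a)^2\leq P^a$, and so
\begin{equation}\label{povm}
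\sum_a\norm{P^a\xi}^2\leq\norm{\xi}^2
\end{equation}
for every vector $\xi$. The sets $Q$ and $A$ are finite, and a \emph{family of measurements} $P$ includes the distribution $\pi$. A \emph{strategy} consists of measurements $B_q$ and $C_q$, $q\in Q$, on a Hilbert space $K$, such that every $B_q^a$ commutes with every $C_{q'}^{a'}$. Tensor product strategies are a special case. Hilbert spaces may be infinite-dimensional unless we say otherwise.

As in \cite{CN}, a \emph{channel} is a normal unital completely positive map. On $M_d(\C)$ we use the normalized trace $\tau$, the inner product $\la x,y\ra=\tau(y^*x)$ and its norm $\norm{\cdot}_2$, and $\Phi^*$ denotes the adjoint of $\Phi$ for this inner product. A channel on $M_d(\C)$ is \emph{bistochastic} if it preserves $\tau$. It is \emph{entanglement breaking} if it consists of a measurement followed by the preparation of a state. Channels $\Phi_1,\dots,\Phi_k$ on $M_d(\C)$ are \emph{compatible} if they are the restrictions of one channel $\Lambda:M_d(\C)^{\ten k}\to M_d(\C)$ to the $k$ tensor factors. A channel is \emph{$k$-extendible} if $k$ copies of it are compatible, and \emph{antidegradable} if it is $2$-extendible.

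Let $G$ be a finite group with left and right regular representations $l$ and $r$. A probability measure $\mu$ and a positive definite function $\vphi$ with $\vphi(e)=1$ define channels on $\mc{B}(\ell^2(G))$ by
\begin{equation*}
\Theta(\mu)(x)=\sum_{s\in G}\mu(s)\,r_sxr_s^*,\qquad \hat\Theta(\vphi)(x)=\big[\vphi(st^{-1})x_{st}\big]_{s,t\in G}.
\end{equation*}
These channels are bistochastic and commute with each other. Moreover, $\Theta(\mu)(l_s)=l_s$ and $\hat\Theta(\vphi)(l_s)=\vphi(s)l_s$; see \cite{CN}.

We need two standard facts. The first lets us bound an operator by following only product vectors.

\begin{prop}\label{spec}
Let $T$ be a bounded self-adjoint operator. If $\sup_m\la T^{2m}\zeta,\zeta\ra<\infty$ for all $\zeta$ in a set with dense linear span, then $\norm{T}\leq1$.
\end{prop}

\begin{proof}
The spectral measure of each such $\zeta$ has bounded even moments, so it is supported in $[-1,1]$. The spectral projection of $T$ for the complement of $[-1,1]$ therefore vanishes on a dense subspace.
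\end{proof}

An \emph{ensemble} for a density matrix $\rho$ is a probability measure $m$ on the unit sphere with $\int p_u\,dm(u)=\rho$.

\begin{prop}\label{roof}
Let $\rho$ be a density matrix on a finite-dimensional space, and let $V$ be a continuous real function on the unit sphere. Then
\begin{equation*}
\min_m\int V\,dm=\sup\{\tr(\rho h)\mid h=h^*,\ \la hu,u\ra\leq V(u)\text{ for all unit vectors }u\},
\end{equation*}
where the minimum is over ensembles for $\rho$. It is attained by an ensemble with finite support.
\end{prop}

\begin{proof}
The convex hull of the compact set $\{(p_u,V(u))\}$ is compact, and the left side, as a function of $\rho$, is its lower boundary. This function is convex and lower semicontinuous, so it is the supremum of its affine minorants. These are the functions $\tr(\,\cdot\,h)$ with $h$ as stated.
\end{proof}

\section{Cloning versus Measurement}

We prove \eqref{main} in a stronger form, in which the number $\om(P)$ is replaced by an operator. This will allow us to prescribe the state on $H$.

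\begin{thm}\label{sqrt}
Let $P$ be a family of measurements on $H$, and let $Y\in\mc{B}(H)$ satisfy $P_f\leq Y$ for every $f:Q\to A$. Then every strategy satisfies
\begin{equation*}
\sum_{q,a}\pi(q)\,P_q^a\ten B_q^aC_q^a\leq Y^{1/2}\ten1 .
\end{equation*}
In particular, $\om^*(P)\leq\sqrt{\om(P)}$.
\end{thm}

\begin{proof}
Replacing $Y$ by $Y+\delta1$ and letting $\delta\to0$ at the end, we may assume that $Y$ is invertible. Put
\begin{equation*}
T_q^a=Y^{-1/4}P_q^aY^{-1/4},\qquad T=\sum_{q,a}\pi(q)\,T_q^a\ten B_q^aC_q^a .
\end{equation*}
The operator $T$ is positive, and we must show that $\norm{T}\leq1$.

Give $H$ the equivalent norm $N(u)=\norm{Y^{1/4}u}$. For $u\in H$, let $f(q)$ be an answer $a$ that maximizes $N(T_q^au)=\norm{P_q^aY^{-1/4}u}$. The Cauchy--Schwarz inequality and $(P_q^a)^2\leq P_q^a$ give
\begin{equation*}
\sum_q\pi(q)\max_aN(T_q^au)\leq\la P_fY^{-1/4}u,Y^{-1/4}u\ra^{1/2}\leq\la Y^{1/2}u,u\ra^{1/2}=N(u).
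\end{equation*}
Together with \eqref{povm}, this yields
\begin{equation}\label{step}
\sum_{q,a}\pi(q)\,N(T_q^au)\,\norm{C_q^a\xi}^2\leq N(u)\norm{\xi}^2,\qquad u\in H,\ \xi\in K,
\end{equation}
and the same inequality holds with $B$ in place of $C$.

Fix $m\geq1$. For sequences $\mathbf q\in Q^m$ and $\mathbf a\in A^m$, write $T_i$, $B_i$, $C_i$ for the operators with indices $q_i,a_i$, and put $\pi(\mathbf q)=\prod_i\pi(q_i)$. Applying \eqref{step} to the sum over $(q_1,a_1)$, then to the sum over $(q_2,a_2)$, and so on, we obtain
\begin{equation}\label{forward}
\sum_{\mathbf q,\mathbf a}\pi(\mathbf q)\,N(T_1\cdots T_mu)\,\norm{C_1\cdots C_m\xi}^2\leq N(u)\norm{\xi}^2 .
\end{equation}
Starting from $(q_m,a_m)$ instead gives
\begin{equation}\label{backward}
\sum_{\mathbf q,\mathbf a}\pi(\mathbf q)\,N(T_m\cdots T_1u)\,\norm{B_m\cdots B_1\xi}^2\leq N(u)\norm{\xi}^2 .
\end{equation}

Since the $B_i$ commute with the $C_j$,
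\begin{equation*}
\la T^m(u\ten\xi),u\ten\xi\ra=\sum_{\mathbf q,\mathbf a}\pi(\mathbf q)\,\la T_1\cdots T_mu,u\ra\,\la C_1\cdots C_m\xi,B_m\cdots B_1\xi\ra .
\end{equation*}
The last factor has modulus at most $\frac12\norm{C_1\cdots C_m\xi}^2+\frac12\norm{B_m\cdots B_1\xi}^2$. Since the $T_i$ are self-adjoint, we also have
\begin{equation*}
\abs{\la T_1\cdots T_mu,u\ra}\leq\norm{Y^{-1/4}u}\,\min\{N(T_1\cdots T_mu),\,N(T_m\cdots T_1u)\}.
\end{equation*}
We use the first entry of the minimum with the $C$ term and the second with the $B$ term. By \eqref{forward} and \eqref{backward},
\begin{equation*}
\la T^m(u\ten\xi),u\ten\xi\ra\leq\norm{Y^{-1/4}u}\,N(u)\norm{\xi}^2 .
\end{equation*}
The right side does not depend on $m$, and product vectors span a dense subspace of $H\ten K$. Proposition \ref{spec} gives $\norm{T}\leq1$. The last assertion is the case $Y=\om(P)1$.
\end{proof}

The next example shows that the square root is exact. The strategy of betting that two independent instances coincide is reminiscent of Feige's counter-example to perfect parallel repetition \cite{Fe}.

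\begin{example}\label{sharp}
Let $\gamma_1,\dots,\gamma_L$, $L\geq2$, be anticommuting self-adjoint unitaries on $\C^d$. Any such family satisfies
\begin{equation}\label{cliff}
\sum_{i=1}^L\la\gamma_iu,u\ra^2\leq1
\end{equation}
for unit vectors $u$, because $(\sum_ic_i\gamma_i)^2=\sum_ic_i^2$ for real $c_i$. On $(\C^d)^{\ten2n}$ take
\begin{equation*}
P_q^a=\bigotimes_{j=1}^{2n}\frac{1+a_j\gamma_{q_j}}{2},\qquad q\in\{1,\dots,L\}^{2n},\quad a\in\{\pm1\}^{2n},
\end{equation*}
with $\pi$ uniform. Expand the product into $4^n$ terms. In each term other than the identity, varying one of the indices $q_j$ that occur produces $L$ anticommuting self-adjoint unitaries. By \eqref{cliff}, the average modulus of their expectations is at most $L^{-1/2}$. Hence $\om(P)\leq4^{-n}+L^{-1/2}$.

Now let the first $n$ factors be maximally entangled with the first receiver, and the last $n$ with the second. The outcome $a=(a',a'')$ is uniformly distributed. The first receiver learns $a'$ and answers $(a',a')$, while the second learns $a''$ and answers $(a'',a'')$. Both are right when $a'=a''$, so $\om^*(P)\geq2^{-n}$. Thus $(\om,\om^*)\to(4^{-n},2^{-n})$ as $L\to\infty$, for every $n$.
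\end{example}

We now fix the state on $H$.

\begin{cor}\label{marg}
Let $H$ be finite-dimensional, and let $\psi$ be a state on $\mc{B}(H\ten K)$ whose marginal on $H$ has density matrix $\rho$. Then there are positive operators $\sigma_f$, indexed by the tables $f:Q\to A$, such that
\begin{equation*}
\sum_f\sigma_f=\rho\qquad\text{and}\qquad\sum_f\tr(\sigma_fP_f)\geq\psi(\Pi)^2 .
\end{equation*}
\end{cor}

\begin{proof}
If $Y\geq P_f$ for all $f$, then $\psi(\Pi)\leq\tr(\rho Y^{1/2})\leq\tr(\rho Y)^{1/2}$ by Theorem \ref{sqrt}. Apply Proposition \ref{roof} with $V(u)=-\max_f\la P_fu,u\ra$ and $h=-Y$. It gives a finite ensemble for $\rho$ on which the average of $\max_f\la P_fu,u\ra$ is at least $\psi(\Pi)^2$. Group its vectors according to a maximizing table.
\end{proof}

Here is the same statement for channels. A message $a$ is encoded under a key $q$, the encoded state is divided between two receivers, and the key is then revealed.

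\begin{cor}\label{chan}
Let $H$ be finite-dimensional, and let $\rho_q^a\geq0$ be operators on $H$ such that $\sum_a\rho_q^a=\rho$ is a density matrix independent of $q$. Let $\Lambda:\mc{B}(K)\to\mc{B}(H)$ be a channel, let $B,C$ be a strategy, and let
\begin{equation*}
w=\sum_{q,a}\pi(q)\,\tr\big(\rho_q^a\,\Lambda(B_q^aC_q^a)\big)
\end{equation*}
be the probability that both receivers recover the message. Then there is a single measurement $(M_f)$ on $H$ such that $\sum_{q,f}\pi(q)\,\tr(\rho_q^{f(q)}M_f)\geq w^2$.
\end{cor}

\begin{proof}
After compressing to its support, we may assume that $\rho$ is invertible. With $t$ denoting the transpose, put $P_q^a=(\rho^{-1/2}\rho_q^a\rho^{-1/2})^t$ and $\psi(x^t\ten y)=\tr(\rho^{1/2}x\rho^{1/2}\Lambda(y))$. Then $\psi$ is a state, being a purification of $\rho$ composed with $\mathrm{id}\ten\Lambda$. Its marginal on $H$ is $\rho^t$, and $\psi(\Pi)=w$. Take $\sigma_f$ from Corollary \ref{marg} and set $M_f=\rho^{-1/2}\sigma_f^t\rho^{-1/2}$.
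\end{proof}

\begin{remark}
Thus, for uncloneable encryption \cite{BL} with a key-independent average ciphertext, the probability that two receivers both recover the message is controlled by attacks that measure before the key is known. The corollary says nothing about the efficiency of the measurement. In the computational setting, cloning and classical transmission can be separated relative to an oracle \cite{NZ}.
\end{remark}

\subsection{Parallel Repetition}

The product $P_1\ten\dots\ten P_n$ of families of measurements has independent questions and tensor product measurements, and the receivers must name all $n$ outcomes.

\begin{cor}\label{rep}
For any families of measurements $P_1,\dots,P_n$,
\begin{equation*}
\om^*(P_1\ten\dots\ten P_n)\leq\prod_{j=1}^n\om(P_j)^{1/4}\leq\prod_{j=1}^n\om^*(P_j)^{1/4}.
\end{equation*}
\end{cor}

\begin{proof}
Put $\kappa(P)=\sup_\psi\sum_{q,a}\pi(q)\psi(P_q^a)^2$, where $\psi$ ranges over states. Since $\om(P)=\sup_\psi\sum_q\pi(q)\max_a\psi(P_q^a)$, we have $\om^2\leq\kappa\leq\om$. For two families, write $\psi(P_q^a\ten R_{q'}^{a'})=\psi(P_q^a\ten1)\,\psi_{q,a}(R_{q'}^{a'})$, where $\psi_{q,a}$ is the conditional state on the second factor. Squaring and summing first over $(q',a')$ gives $\kappa(P\ten R)\leq\kappa(P)\kappa(R)$. By Theorem \ref{sqrt}, the product family therefore satisfies $(\om^*)^4\leq\om^2\leq\kappa\leq\prod_j\om(P_j)$.
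\end{proof}

\subsection{Three Consistent Players}

Suppose that three players usually give the same answer to the same question. We show that one of them can answer all the questions at once.

\begin{thm}\label{three}
Let $P_q$, $B_q$, $C_q$ be measurements on finite-dimensional spaces $H_1$, $H_2$, $H_3$, and let $\psi$ be a state on their tensor product with
\begin{equation*}
\sum_{q,a}\pi(q)\,\psi(P_q^a\ten B_q^a\ten C_q^a)\geq1-\eps .
\end{equation*}
Then there is a measurement $(M_f)$ on $H_1$, indexed by the tables $f:Q\to A$, such that
\begin{equation*}
\sum_{q,f}\pi(q)\,\psi(M_f\ten B_q^{f(q)}\ten1)\geq1-6\eps,\qquad\sum_{q,f}\pi(q)\,\psi(M_f\ten1\ten C_q^{f(q)})\geq1-6\eps .
\end{equation*}
Consequently, if players $2$ and $3$ receive a random pair $(q,q')$ with both marginals equal to $\pi$, their answers equal $(f(q),f(q'))$ with probability at least $1-12\eps$, where the random table $f$ is independent of the questions.
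\end{thm}

\begin{proof}
We may assume that the marginal $\rho$ on $H_1$ is invertible. On families $X=(X_q^a)$ of self-adjoint operators on $H_1$, define a semi-inner product by
\begin{equation*}
(X,Z)=\sum_{q,a}\pi(q)\,\tr(\rho^{1/2}X_q^a\rho^{1/2}Z_q^a).
\end{equation*}
A family of measurements satisfies $(X,X)\leq1$, as one sees by adding the nonnegative terms with unequal answers.

Take $\sigma_f$ from Corollary \ref{marg}, and put $M_f=\rho^{-1/2}\sigma_f\rho^{-1/2}$ and $M_q^a=\sum_{f(q)=a}M_f$. Then $(M,P)\geq1-2\eps$. Define measurements $R_q$ on $H_1$ by
\begin{equation*}
\tr(\rho^{1/2}x\rho^{1/2}R_q^a)=\psi(x\ten B_q^a\ten1),\qquad x\in\mc{B}(H_1).
\end{equation*}
Then $(P,R)\geq1-\eps$, and $(M,R)$ is the first of the two quantities to be bounded. Extend $M$, $P$ and $R$ to unit vectors by adding mutually orthogonal components. This leaves their pairwise inner products unchanged, so the triangle inequality gives
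\begin{equation*}
1-(M,R)\leq\Big(\sqrt{1-(M,P)}+\sqrt{1-(P,R)}\Big)^2\leq(\sqrt2+1)^2\eps\leq6\eps .
\end{equation*}
The same argument applies to $C$. The three measurements $M$, $B_q$ and $C_{q'}$ can be performed together, and the last assertion follows from the union bound.
\end{proof}

\begin{cor}
Consider a two-player one-round game with classical value $v$ and disjoint question sets, and let $\pi$ be the distribution of a randomly chosen one of its two questions. In a three-player game, let the referee do each of the following with probability $1/2$:
\begin{enumerate}
\item send one question drawn from $\pi$ to all three players and check that their answers agree;
\item play the original game with players $2$ and $3$, assigning the two roles at random.
\end{enumerate}
The new game has classical value at least $v$, and every finite-dimensional entangled strategy wins it with probability at most $1-(1-v)/24$.
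\end{cor}

\begin{proof}
For the first claim, all players use the same optimal table. For the second, let the two tests fail with probabilities $\eps$ and $\eps'$. By Theorem \ref{three}, a random table wins the original game with probability at least $1-\eps'-12\eps$. Hence $1-v\leq\eps'+12\eps\leq24\cdot\frac12(\eps+\eps')$.
\end{proof}

\section{Fixed Points of Compatible Channels}

We now replace answers by real-valued observables and allow any number of receivers. For self-adjoint $x$ and a unit vector $u$, put $\Var_u(x)=\la x^2u,u\ra-\la xu,u\ra^2$. Operators on a tensor factor are identified with their amplifications.

\begin{thm}\label{var}
Let $\psi$ be a state on a finite-dimensional tensor product $H_0\ten H_1\ten\dots\ten H_k$, with marginal $\rho$ on $H_0$. There is an ensemble $m$ for $\rho$ such that
\begin{equation}\label{varineq}
(k-1)\int\Var_u(x)\,dm(u)\leq\sum_{l=1}^k\psi\big((x-y_l)^2\big)
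\end{equation}
for all self-adjoint $x\in\mc{B}(H_0)$ and $y_l\in\mc{B}(H_l)$.
\end{thm}

\begin{proof}
We first treat the sum of \eqref{varineq} over finitely many tuples $(x_\alpha,y_{\alpha1},\dots,y_{\alpha k})$. By Proposition \ref{roof}, it suffices to show that
\begin{equation*}
D=\sum_\alpha\sum_{l=1}^k(x_\alpha-y_{\alpha l})^2-(k-1)h\geq0
\end{equation*}
whenever $h\in\mc{B}(H_0)$ is self-adjoint and $\la hu,u\ra\leq\sum_\alpha\Var_u(x_\alpha)$ for all unit vectors $u\in H_0$.

Let $\zeta$ be an eigenvector of $D$ with eigenvalue $\lambda$. Choose a product of unit vectors $\mathbf u=u_0\ten\dots\ten u_k$ that maximizes $\abs{\la\mathbf u,\zeta\ra}$. The maximum is positive, so we may define a linear functional $F=\la\,\cdot\,,\zeta\ra/\la\mathbf u,\zeta\ra$. It satisfies
\begin{equation*}
F(\mathbf u)=1,\qquad F(D\mathbf u)=\lambda,\qquad\abs{F(w_0\ten\dots\ten w_k)}\leq\prod_{l=0}^k\norm{w_l}.
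\end{equation*}
For vectors $v_l\perp u_l$, write $F(v_l)$ and $F(v_l,v_{l'})$ for the value of $F$ on $\mathbf u$ with the indicated factors replaced. Insert $w_l=u_l+tv_l$ in the last inequality and expand in the real variable $t$. The first order, with arbitrary phases on the $v_l$, gives $F(v_l)=0$. The second order then gives
\begin{equation*}
2\,\mathrm{Re}\sum_{0\leq l<l'\leq k}F(v_l,v_{l'})\leq\sum_{l=0}^k\norm{v_l}^2 .
\end{equation*}
Replacing $v_0$ by $iv_0$, and $v_l$ by $-iv_l$ for $l\geq1$, preserves the terms with $l=0$ and changes the sign of the others. Averaging the two inequalities, we obtain
\begin{equation}\label{second}
2\,\mathrm{Re}\sum_{l=1}^kF(v_0,v_l)\leq\norm{v_0}^2+\sum_{l=1}^k\norm{v_l}^2 .
\end{equation}

Fix $\alpha$ and write $x_\alpha u_0=c_0u_0+v_0$ and $y_{\alpha l}u_l=c_lu_l+v_l$, with $c_l$ real and $v_l\perp u_l$. The first-order condition shows that $F(b\mathbf u)=\la bu_l,u_l\ra$ for every $b\in\mc{B}(H_l)$, and that $F(x_\alpha y_{\alpha l}\mathbf u)=c_0c_l+F(v_0,v_l)$. By \eqref{second},
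\begin{align*}
\mathrm{Re}\sum_{l=1}^kF\big((x_\alpha-y_{\alpha l})^2\mathbf u\big)
&=\sum_{l=1}^k\Big((c_0-c_l)^2+\norm{v_0}^2+\norm{v_l}^2-2\,\mathrm{Re}\,F(v_0,v_l)\Big)\\
&\geq(k-1)\norm{v_0}^2=(k-1)\Var_{u_0}(x_\alpha).
\end{align*}
Summing over $\alpha$ and using $F(h\mathbf u)=\la hu_0,u_0\ra$ gives $\lambda\geq0$. Hence $D\geq0$.

It remains to find one ensemble for all tuples. The ensembles for $\rho$ form a weak* compact convex set, on which each inequality \eqref{varineq} is a continuous affine constraint. Both sides are homogeneous of degree two in the tuple, so we have shown that every nonnegative combination of finitely many constraints can be satisfied. By the minimax theorem, any finitely many constraints can be satisfied simultaneously. By compactness, so can all of them.
\end{proof}

\begin{remark}
The constant $k-1$ is optimal. Let $H_0$ be maximally entangled with $H_1$, and take $x=\gamma_i$, $y_1=\gamma_i^t$ and $y_2=\dots=y_k=0$, with $\gamma_i$ as in Example \ref{sharp}. The right sides of \eqref{varineq} add up to $(k-1)L$, whereas $\sum_i\Var_u(\gamma_i)\geq L-1$ for every $u$, by \eqref{cliff}.
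\end{remark}

\begin{thm}\label{compat}
Let $\Phi_1,\dots,\Phi_k$ be compatible bistochastic channels on $M_d(\C)$. Then there is an ensemble $m$ for $\frac1d1$ such that the entanglement breaking bistochastic channel
\begin{equation*}
\Psi(x)=d\int\la xu,u\ra\,p_u\,dm(u)
\end{equation*}
satisfies $\sum_{l=1}^k\Phi_l\Phi_l^*\leq\mathrm{id}+(k-1)\Psi$ as operators on $(M_d(\C),\norm{\cdot}_2)$.
\end{thm}

\begin{proof}
Let $\Lambda$ be a joint channel, and define a state by $\psi(x^t\ten y)=\tau(x\Lambda(y))$. All of its one-factor marginals are tracial. For self-adjoint $x$ and $y_l=\Phi_l^*(x)$,
\begin{equation*}
\psi\big((x^t-y_l)^2\big)=\norm{x}_2^2-2\tau(x\Phi_l(y_l))+\norm{y_l}_2^2=\norm{x}_2^2-\norm{\Phi_l^*(x)}_2^2 .
\end{equation*}
Let $m$ be the image under complex conjugation of the ensemble from Theorem \ref{var}. Since $\Var_{\bar u}(x^t)=\Var_u(x)$ and
\begin{equation}\label{dir}
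\int\Var_u(x)\,dm(u)=\norm{x}_2^2-\la\Psi(x),x\ra ,
\end{equation}
inequality \eqref{varineq} becomes $\sum_l\norm{\Phi_l^*(x)}_2^2\leq\norm{x}_2^2+(k-1)\la\Psi(x),x\ra$. All the maps involved preserve adjoints, so the general case follows by taking real and imaginary parts of $x$.
\end{proof}

\begin{cor}\label{fix}
For every antidegradable bistochastic channel $\Phi$ on $M_d(\C)$ there is an entanglement breaking bistochastic channel $\Psi$ such that
\begin{equation*}
\norm{x-\Psi(x)}_2^2\leq\la x-\Psi(x),x\ra\leq4\,\mathrm{Re}\la x-\Phi(x),x\ra,\qquad x\in M_d(\C).
\end{equation*}
\end{cor}

\begin{proof}
Take $\Psi$ from Theorem \ref{compat} with $k=2$. The first inequality holds because $0\leq\Psi\leq\mathrm{id}$ as an operator on $(M_d(\C),\norm{\cdot}_2)$. For the second, we have $\mathrm{id}-\Psi\leq2(\mathrm{id}-\Phi\Phi^*)$, and $(\mathrm{id}-\Phi)(\mathrm{id}-\Phi)^*\geq0$ gives $\mathrm{id}-\Phi\Phi^*\leq2\,\mathrm{id}-\Phi-\Phi^*$.
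\end{proof}

In particular, if $x$ is a self-adjoint fixed point of $\Phi$, then by \eqref{dir} every vector in the support of $m$ is an eigenvector of $x$. These vectors span $\C^d$, so the fixed points commute and $\Phi$ has no noiseless subsystem. Corollary \ref{fix} is a stable form of this classical fact: one measurement captures all approximate fixed points, however many there are.

\begin{example}
Let $G$ be a finite group, and suppose that $\Phi=\Theta(\mu)\circ\hat\Theta(\vphi)$ is $k$-extendible, with $k\geq2$. We have $\Phi^*(l_s)=\overline{\vphi(s)}\,l_s$. Theorem \ref{compat} gives a probability measure on the positive definite functions $\chi(s)=\la l_su,u\ra$, with average $\delta_e$, such that
\begin{equation*}
\abs{\vphi(s)}^2\leq\frac1k+\Big(1-\frac1k\Big)\,\E\,\abs{\chi(s)}^2,\qquad s\in G.
\end{equation*}
For $\vphi=1$, almost every $\chi$ has modulus one and is therefore a character. An average of characters can equal $\delta_e$ only if $G$ is abelian. This recovers the obstruction found in \cite{CN} for entanglement breaking $\Theta(\mu)$.
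\end{example}

\section{Fourier Analysis and Further Properties}

\subsection{Three-Player XOR Games}

A \emph{three-player XOR game} is a real array $\Gamma(q_1,q_2,q_3)$ whose entries have absolute sum $1$. Its \emph{entangled bias} is
\begin{equation*}
\beta^*(\Gamma)=\sup\Big\|\sum_{q_1,q_2,q_3}\Gamma(q_1,q_2,q_3)\,a(q_1)\ten b(q_2)\ten c(q_3)\Big\|,
\end{equation*}
where $a$, $b$, $c$ take values in the self-adjoint contractions on arbitrary Hilbert spaces. The \emph{classical bias} $\beta(\Gamma)$ is the same supremum over scalars. For two players, the two biases agree up to Grothendieck's constant. For three players their ratio is unbounded \cite{PWPVJ}, so classical hardness results do not transfer by comparison. We use instead the following simpler relative of Theorem \ref{sqrt}.

\begin{prop}\label{tri}
Let $T=\sum_it_i\,a_i\ten b_i\ten c_i$ be a finite sum, and suppose that $T$ is self-adjoint. Then
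\begin{equation*}
\norm{T}\leq\sup_{u_1,u_2,u_3}\sum_i\abs{t_i}\,\norm{a_iu_1}\,\norm{b_iu_2}\,\norm{c_iu_3},
\end{equation*}
where the supremum is over unit vectors.
\end{prop}

\begin{proof}
By scaling, it suffices to show that $\norm{T}\leq1$ when the supremum is at most $1$. In that case $T$ maps each product of unit vectors into the absolutely convex hull of such products. It therefore preserves this hull, which is bounded. Proposition \ref{spec} applies.
\end{proof}

An instance of \emph{label cover} is a simple bipartite graph with a map $p_e:\{1,\dots,s\}\to\{1,\dots,r\}$ on each edge $e=(v,w)$. A labelling $\ell$ of the vertices satisfies $e$ if $p_e(\ell(w))=\ell(v)$, and the \emph{value} of the instance is the largest fraction of edges satisfied by a labelling. We use the following consequence of the PCP theorem and Raz's parallel repetition theorem \cite{ALMSS,Raz}. For every $\delta>0$ there are $r$ and $s$ for which it is NP-hard to distinguish instances of value $1$ from instances of value at most $\delta$.

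\begin{thm}\label{xor}
For every $\eps>0$, it is NP-hard under polynomial-time reductions to distinguish three-player XOR games with $\beta(\Gamma)\geq1-\eps$ from those with $\beta^*(\Gamma)\leq\eps$.
\end{thm}

\begin{proof}
The test and the decoding are H\aa stad's \cite{Ha}. Fix a rational $\eta$ with $0<\eta\leq\min\{\eps/2,1/4\}$, put $\delta=\eta\eps^2$, and take an instance of label cover. Choose independently a uniform edge $e=(v,w)$, uniform $x\in\{\pm1\}^r$, $y\in\{\pm1\}^s$ and $\sigma\in\{\pm1\}$, and a vector $\zeta\in\{\pm1\}^s$ whose coordinates independently equal $-1$ with probability $\eta$. Put
\begin{equation*}
z_j=\sigma\,x_{p_e(j)}\,y_j\,\zeta_j ,\qquad 1\leq j\leq s.
\end{equation*}
The three questions are $(v,x)$, $(w,y)$ and $(w,z)$. Let $\Gamma_0(q_1,q_2,q_3)$ be the expectation of $\sigma$ times the indicator that these questions are $q_1,q_2,q_3$.

The sign $x_{p_e(1)}y_1z_1=\sigma\zeta_1$ is determined by the questions and has correlation $1-2\eta$ with $\sigma$. Hence the absolute sum of $\Gamma_0$ lies in $[1/2,1]$. Let $\Gamma$ be its normalization, which can be computed in polynomial time since $r$ and $s$ are constants.

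If a labelling $\ell$ satisfies every edge, the answers $x_{\ell(v)}$, $y_{\ell(w)}$ and $z_{\ell(w)}$ have product $\sigma\zeta_{\ell(w)}$. Thus $\beta(\Gamma)\geq1-2\eta\geq1-\eps$.

Now suppose that the value is at most $\delta$, and consider an entangled strategy. Expand it in characters:
\begin{equation*}
a(v,x)=\sum_{I\subseteq\{1,\dots,r\}}\hat a_v(I)\prod_{i\in I}x_i ,
\end{equation*}
and similarly for $b$ and $c$. For $J\subseteq\{1,\dots,s\}$, let $I_e(J)$ be the set of labels with an odd number of preimages in $J$ under $p_e$. Orthogonality of characters gives
\begin{equation*}
T:=\E\,\big[\sigma\,a(v,x)\ten b(w,y)\ten c(w,z)\big]=\E_e\sum_{\abs{J}\text{ odd}}(1-2\eta)^{\abs{J}}\,\hat a_v(I_e(J))\ten\hat b_w(J)\ten\hat c_w(J).
\end{equation*}

Fix unit vectors $u_1,u_2,u_3$, and put
\begin{equation*}
\alpha_v(I)=\norm{\hat a_v(I)u_1}^2,\qquad\beta_w(J)=\norm{\hat b_w(J)u_2}^2,\qquad\gamma_w(J)=\norm{\hat c_w(J)u_3}^2 .
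\end{equation*}
By Plancherel's theorem, each of $\alpha_v$, $\beta_w$ and $\gamma_w$ has total mass at most $1$. Label $v$ by drawing $I$ from $\alpha_v$ and then a uniform element of $I$. Label $w$ independently in the same way from $\beta_w$. On the remaining mass, and on the empty set, use an arbitrary label.

If $\abs{J}$ is odd, then $I_e(J)$ is nonempty and each of its elements has a preimage in $J$. So when the sets drawn are $I_e(J)$ and $J$, the edge $e$ is satisfied with probability at least $1/\abs{J}$. It follows that
\begin{equation*}
\E_e\sum_{\abs{J}\text{ odd}}\frac{\alpha_v(I_e(J))\,\beta_w(J)}{\abs{J}}\leq\delta .
\end{equation*}
Since $(1-2\eta)^{2\abs{J}}\leq1/(4\eta\abs{J})$, the Cauchy--Schwarz inequality yields
\begin{equation*}
\E_e\sum_{\abs{J}\text{ odd}}(1-2\eta)^{\abs{J}}\sqrt{\alpha_v(I_e(J))\,\beta_w(J)\,\gamma_w(J)}\leq\sqrt{\frac{\delta}{4\eta}}=\frac\eps2 .
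\end{equation*}
This holds for all $u_1,u_2,u_3$, so $\norm{T}\leq\eps/2$ by Proposition \ref{tri}. Normalizing $\Gamma_0$ at most doubles the bias, whence $\beta^*(\Gamma)\leq\eps$.
\end{proof}

\subsection{Minimum Output Entropy}

We return to the composed channels $\Theta(\mu)\circ\hat\Theta(\vphi)$, whose additivity properties were proposed for study in \cite{CN}. Here they act on density matrices, $S$ is the von Neumann entropy, and $S_{\min}$ is its minimum over outputs.

Additivity of $S_{\min}$ fails for general channels \cite{H}, and explicit counter-examples are now known \cite{SG}. Montanaro asked whether the loss over many uses is bounded by a constant factor \cite{Mo}. For the min-entropy this was recently established, with the factor two \cite{X}. That result does not settle the von Neumann case, since the two entropies can differ by an unbounded factor. For abelian groups we can treat the von Neumann entropy directly, by letting the earlier and the later channel uses play the part of two receivers. The proof builds on Shor's argument for entanglement breaking channels \cite{Sh}; compare also the additivity of uncertainty relations in \cite{Sch}.

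\begin{thm}\label{moe}
For $1\leq j\leq n$, let $G_j$ be a finite abelian group and let $\Phi_j=\Theta(\mu_j)\circ\hat\Theta(\vphi_j)$. Then
\begin{equation*}
S_{\min}(\Phi_1\ten\dots\ten\Phi_n)\geq\frac12\sum_{j=1}^nS_{\min}(\Phi_j).
\end{equation*}
\end{thm}

\begin{proof}
First consider one channel $\Phi=\Theta(\mu)\circ\hat\Theta(\vphi)$. We claim that, for every pure state $\rho$,
\begin{equation}\label{sand}
S(\Phi(\rho))\leq S(\hat\Theta(\vphi)(\rho))+S(\Theta(\mu)(\rho))\leq2S(\Phi(\rho)).
\end{equation}
The second inequality holds because the two factors commute and bistochastic channels do not decrease entropy. For the first, note that $S(\Theta(\mu)(\rho))$ is the Holevo quantity of the states $r_s\rho r_s^*$ with weights $\mu(s)$. After $\hat\Theta(\vphi)$ is applied to these states, their Holevo quantity is $S(\Phi(\rho))-S(\hat\Theta(\vphi)(\rho))$. It cannot have increased, which proves the claim.

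Write $\vphi(st^{-1})=\la\xi_s,\xi_t\ra$ with unit vectors $\xi_s$, and define the concave function
\begin{equation*}
F(\rho)=S\Big(\sum_{s\in G}\la\rho\delta_s,\delta_s\ra\,p_{\xi_s}\Big).
\end{equation*}
The isometry $\delta_s\mapsto\delta_s\ten\xi_s$ dilates $\hat\Theta(\vphi)$, so $F(\rho)=S(\hat\Theta(\vphi)(\rho))$ for pure $\rho$. Since $G$ is abelian, $\Theta(\mu)$ is a Schur map in the basis of characters. It has a concave function $F'$ of the same form with respect to that basis.

The product $\Phi=\bigotimes_j\Phi_j$ is a composed channel over $\prod_jG_j$, with vectors $\xi_s=\bigotimes_j\xi_{s_j}$. Fix a pure input $\rho$. Let $\rho_j$ be the random pure state left on factor $j$ when the factors before $j$ are measured in the standard basis and the factors after $j$ are measured in the basis of characters.

The number $F(\rho)$ is the entropy of registers $E_1,\dots,E_n$ prepared in the states $\xi_{s_j}$, where $s$ is the outcome of measuring $\rho$ in the standard basis. The chain rule, data processing and concavity of $F_j$ give, in turn,
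\begin{equation*}
F(\rho)=\sum_jS(E_j\mid E_1\cdots E_{j-1})\geq\sum_jS(E_j\mid s_1,\dots,s_{j-1})\geq\sum_j\E\,F_j(\rho_j).
\end{equation*}
Using the chain rule in the opposite order gives $F'(\rho)\geq\sum_j\E\,F_j'(\rho_j)$, with the same random states $\rho_j$. By \eqref{sand},
\begin{equation*}
2S(\Phi(\rho))\geq F(\rho)+F'(\rho)\geq\sum_j\E\,\big[F_j(\rho_j)+F_j'(\rho_j)\big]\geq\sum_jS_{\min}(\Phi_j).\qedhere
\end{equation*}
\end{proof}

These channels are Weyl-covariant. Their classical capacity therefore lies between $\log\abs{G}-S_{\min}(\Phi)$ and $\log\abs{G}-\frac12S_{\min}(\Phi)$.

\section{Outlook}

With $k$ receivers, the strategy of Example \ref{sharp}, applied to $k$ blocks, succeeds with probability close to $\om^{1-1/k}$. Theorem \ref{var} suggests that this is the best possible exponent, but we have proved it only for $k=2$. In Theorem \ref{sqrt} the two receivers need only commute with each other, while the system $H$ is a separate tensor factor. We do not know whether Theorems \ref{three} and \ref{xor} remain true when all three players are merely required to commute.

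Theorem \ref{moe} covers only abelian groups, and we do not know whether its constant is optimal. We have not been able to decide whether the minimum output von Neumann entropy is additive up to a universal factor for all bistochastic channels, or even for the composed channels over nonabelian groups. A natural step toward this would be a version of Theorem \ref{var} with entropies in place of variances.

\end{document}
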